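\documentclass[10pt,letterpaper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,amsthm,booktabs,enumitem,float}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\title{The Scaling Limit of Long-Range First-Passage Percolation\\ in the Superlinear Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

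\begin{abstract}
We consider first-passage percolation on $\Z^d$ in which an edge of length $r$ has rate about $r^{-2d-\theta}$. For $0<\theta<1$, Chatterjee and Dey showed that the passage time over distance $n$ is $n^{\theta+o(1)}$. We prove that the rescaled passage times converge, locally uniformly and in every dimension, to a self-similar random metric. This metric is an explicit function of a Poisson measure and does not depend on the microscopic weights. The growth set has a random limit shape, and geodesics spend almost all their time on macroscopic edges. The proof bounds the $\theta$-variation of every path by its passage time, then fills the gaps between long edges from a thin strip of the Poisson measure. At the endpoint $\theta=1$, we show that the passage time has order $n/(\log n)^{(d+1)/2}$.
\end{abstract}

\section{Introduction}
Long-range first-passage percolation joins every two sites of $\Z^d$ by an edge, and gives an edge of length $r$ a random crossing time of order $r^{2d+\theta}$. With exponential crossing times, it describes an infection that spreads by rare long jumps. Chatterjee and Dey \cite{CD} determined its growth phases. The time needed to travel distance $n$ is $n^{\theta+o(1)}$ when $0<\theta<1$, and it is linear when $\theta>1$. This leaves two questions: whether the superlinear phase $0<\theta<1$ has a scaling limit, and how fast the growth is at $\theta=1$.

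For $0<\theta<1$, we show that the whole passage-time metric converges after rescaling (Theorem~\ref{th:limit}). The limit is random and self-similar. It is rotation invariant if the rates are asymptotically isotropic. The set reached by time $t$ therefore has a random limit shape (Corollary~\ref{co:shape}). Short edges are needed to connect the long ones, but their share of the passage time vanishes (Corollary~\ref{co:geo}). At $\theta=1$, the radius of the growth set has order $t(\log t)^{(d+1)/2}$ (Theorem~\ref{th:end}). There we determine the order up to constant factors and do not prove a shape theorem.

\begin{table}[H]
\centering
\caption{Passage times over distance $n$ for rates $r^{-2d-\theta}$.}
\small\vspace{5pt}
\begin{tabular}{@{}lll@{}}
\toprule
Range & Passage time & Reference\\
\midrule
$0<\theta<1$ & $n^\theta$ times a random metric & Theorem~\ref{th:limit}; exponent in \cite{CD}\\
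$\theta=1$ & of order $n/(\log n)^{(d+1)/2}$ & Theorem~\ref{th:end}\\
$\theta>1$ & linear in $n$ & \cite{CD}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Related work.} The closest result is that of \cite{CD}, whose decay exponent is $\alpha=2d+\theta$. Komj\'athy, Lapinskas, Lengler and Schaller \cite{KLLS} found the exponent of an analogous polynomial phase on spatial random graphs. To our knowledge, neither a limit law in the superlinear phase nor the order at its endpoint was known. In the physics literature the endpoint is listed with growth $t\log t$ \cite{HF,ZXCGS}. Theorem~\ref{th:end} confirms this for $d=1$ and gives faster growth for $d\ge2$. For graph distances in critical long-range percolation, a different model, see \cite{Bau} and the scaling limit in \cite{DFH}. Other continuum optimization problems built from Poisson measures appear in \cite{HM,Ken}.

Our method comes from Autran's work on mean-field systems with stable common noise \cite{Aut}, which does not treat percolation. We take two devices from it. The first is to realize all microscopic models on one Poisson master, with ranks for the marks and uniform labels for thinning \cite[Section~3.2]{Aut}. The second is the mechanism of the positive-strip estimate \cite[Lemmas~A.2 and~A.3]{Aut}: for an index below one, count the large jumps, add up the small ones, and feed the resulting bound back into itself with a small coefficient. In \cite{Aut} the jumps are selected predictably, so compensation applies. A geodesic depends on the entire environment, and we replace compensation by a union bound of the kind used for greedy lattice animals \cite{CGGK}. Setting aside a strip of labels is a form of sprinkling. The recursive bridging in Proposition~\ref{pr:strip} follows \cite{Bis,CD}. At the endpoint, our first-moment count resembles that of \cite{BT}, and the telescoping of polygon lengths is familiar from Jones's traveling salesman theorem \cite{Jon}.

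\paragraph{Organization.} Section~\ref{se:limit} constructs the metric and states the limit theorem. Section~\ref{se:geom} presents the two estimates behind it and its geometric consequences. Section~\ref{se:end} concerns $\theta=1$. Complete proofs are in Appendices~\ref{ap:est}, \ref{ap:limit} and~\ref{ap:end}.

\subsection{Notation and conventions}
Fix $d\ge1$ and a norm $\|\cdot\|$ on $\R^d$. The Euclidean norm is $|\cdot|$, its closed balls are $B(z,r)$, and $|\cdot|_\infty$ is the maximum norm. Integer parts $\fl{x}$ are taken coordinatewise. An edge is an unordered pair $e=\{x,y\}$ of distinct points of $\Z^d$, with length $|e|\coloneqq|x-y|$. Paths are finite. The scale parameter $n\ge1$ is real. The arrow $\Longrightarrow$ denotes weak convergence of laws. Positive constants $c,C$ depend on the model and on parameters fixed in the argument at hand, but never on the scale.

\section{A limiting metric under Poisson coupling}\label{se:limit}
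\subsection{Model and coupling}
\begin{assumption}[Rates and weights]\label{as}
The function $\psi:(0,\infty)\to(0,\infty)$ is continuous, strictly increasing, and regularly varying at infinity with index $\theta\in(0,1]$. The kernel $J:\Z^d\setminus\{0\}\to(0,\infty)$ is even, and
\[
 J(x)\,\|x\|^{2d}\,\psi(\|x\|)\xrightarrow[|x|\to\infty]{}1 .
\]
The variables $(\omega_e)$ are positive and i.i.d. Their distribution function satisfies $F(t)/t\to1$ as $t\downarrow0$.
\end{assumption}
No moment of $\omega_e$ is required. Exponential weights with rates $\|x\|_1^{-2d-\theta}L(\|x\|_1)$, for positive slowly varying $L$, are included. For $e=\{x,y\}$ and a path $\gamma$, set
\[
 \tau_e\coloneqq\frac{\omega_e}{J(x-y)},\qquad
 \tau(\gamma)\coloneqq\sum_{e\in\gamma}\tau_e,\qquad
 T(x,y)\coloneqq\inf\{\tau(\gamma):\gamma\text{ joins }x\text{ to }y\}.
\]
A path attaining the infimum is a geodesic. Assumption~\ref{as} implies that, for every edge and every $t>0$,
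\begin{equation}\label{eq:edge}
 c\min\left\{1,\frac{t}{|e|^{2d}\psi(|e|)}\right\}\le\Pp(\tau_e\le t)\le\frac{Ct}{|e|^{2d}\psi(|e|)} .
\end{equation}

The master $\Pi$ is a Poisson measure on $\R^d\times\R^d\times(0,\infty)\times[0,1]$ with intensity $\frac12\dd u\dd v\dd w\dd a$. An atom $(u,v,w,a)$ has endpoints $u,v$, rank $w$ and label $a$. Let $Q(z)\coloneqq\inf\{t:F(t)\ge1-\ee^{-z}\}$ for $z>0$. This function is positive and nondecreasing, and $Q(z)/z\to1$ as $z\downarrow0$. For an interval $I\subset[0,1]$ of length $|I|>0$ and an edge $e=\{x,y\}$, define
\begin{equation}\label{eq:coupling}
 E_e^{n,I}\coloneqq n^{-2d}\min\bigl\{w:(u,v,w,a)\in\Pi,\ \{\fl{nu},\fl{nv}\}=e,\ a\in I\bigr\},\qquad
 \tau_e^{n,I}\coloneqq\frac{Q(E_e^{n,I})}{J(x-y)} .
\end{equation}
For fixed $n$ and $I$, the $E_e^{n,I}$ are independent exponential variables of rate $|I|$. Let $T^{n,I}$ be the passage time for the weights $\tau^{n,I}$. It decreases when $I$ grows. We drop $I$ when $I=[0,1]$. Then $T^n$ has the law of $T$ for each $n$. The rescaled passage time is
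\[
 D_n(x,y)\coloneqq\frac{T^n(\fl{nx},\fl{ny})}{\psi(n)},\qquad x,y\in\R^d .
\]

\subsection{The metric and its convergence}
Give the atom $(u,v,w,a)$ the cost $w\|u-v\|^{2d+\theta}$. A \emph{chain} from $x$ to $y$ is a finite, possibly empty, sequence of atoms, each traversed in one of its two directions. Suppose it has $m$ atoms, and the $i$th is traversed from $u_i$ to $v_i$ and has cost $t_i$. With $v_0\coloneqq x$ and $u_{m+1}\coloneqq y$, its \emph{gaps} are $g_i\coloneqq u_{i+1}-v_i$ for $0\le i\le m$. For $K>0$, define
\begin{equation}\label{eq:D}
 D^K(x,y)\coloneqq\inf_{\text{chains}}\left\{\sum_{i=1}^mt_i+K\sum_{i=0}^m|g_i|^\theta\right\},
 \qquad D(x,y)\coloneqq\sup_{K>0}D^K(x,y).
\end{equation}
The infimum runs over a countable set. Since $|\cdot|^\theta$ is subadditive, each $D^K$ is a pseudometric. The empty chain gives $D^K(x,y)\le K|x-y|^\theta$, so $D^K$ is continuous. Measuring the gaps in another norm does not change $D$.

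\begin{theorem}[Scaling limit]\label{th:limit}
Under Assumption~\ref{as}, let $0<\theta<1$. For all $R,p\in[1,\infty)$,
\begin{equation}\label{eq:limit}
 \Ee\left[\sup_{x,y\in[-R,R]^d}|D_n(x,y)-D(x,y)|^p\right]\xrightarrow[n\to\infty]{}0 .
\end{equation}
The limit has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, $D$ is a metric that induces the Euclidean topology and has compact closed balls. It is locally H\"older continuous of every order below $\theta$.
\item For $\lambda>0$, $z\in\R^d$ and a linear isometry $O$ of $\|\cdot\|$, the field $(x,y)\mapsto D(z+\lambda Ox,z+\lambda Oy)$ has the law of $\lambda^\theta D$.
\item For $x\ne y$ and $\eps>0$, we have $\Pp(D(x,y)<\eps)>0$. In particular, $D(x,y)$ is not deterministic.
\end{enumerate}
\end{theorem}
\begin{remark*}
The law of $D$ depends only on $d$, $\theta$ and the norm. For the Euclidean norm, $T(0,x)/\psi(|x|)$ converges in law and with all moments as $|x|\to\infty$, and the limit does not depend on the direction.
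\end{remark*}

\paragraph{Proof idea.} Remove from a geodesic all edges shorter than $hn$. By Proposition~\ref{pr:var} below, the gap penalties of the resulting chains have a bounded sum over dyadic values of $h$. One of these penalties is therefore small, which shows that $D_n$ is asymptotically at least $D^K$. For the converse, reserve the labels in $[0,\eta]$ and choose a chain among the other atoms. By Proposition~\ref{pr:strip}, the reserved strip fills its gaps at a mean cost of at most $K$ times their penalty, with $K$ depending on $\eta$. Reserving the strip multiplies the mean of $D$ by only $(1-\eta)^{-1}$. Appendix~\ref{ap:limit} combines the two bounds.

\section{Path variation and the geometry of growth}\label{se:geom}
In this section Assumption~\ref{as} holds with $0<\theta<1$.

\subsection{A variation bound and a strip estimate}
For a path $\gamma$ and $r\ge1$, set
\[
 V(\gamma)\coloneqq\sum_{e\in\gamma}\psi(|e|),\qquad
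 H_r(\gamma)\coloneqq1+\sum_{e\in\gamma}\min\left\{1,\frac{|e|}r\right\}.
\]
Thus $H_r$ counts the edges longer than $r$ and adds the lengths of the others in units of $r$.

\begin{proposition}[Variation bound]\label{pr:var}
For every $\eps\in(0,1)$ there is $C_\eps<\infty$ with the following property. Let $m\ge0$ be an integer and let $\Lambda$ be a lattice translate of $\{0,\ldots,2^m-1\}^d$. With probability at least $1-\eps$, every self-avoiding path $\gamma$ in $\Lambda$ satisfies
\[
 V(\gamma)\le C_\eps\,\tau(\gamma)+\eps\,\psi(2^m).
\]
\end{proposition}

\begin{proposition}[Strip estimate]\label{pr:strip}
For $\eta\in(0,1]$ and $p\in[1,\infty)$ there is $C_{\eta,p}<\infty$ such that, for all $n\ge1$ and distinct $x,y\in\Z^d$,
\[
 \bigl\|T^{n,[0,\eta]}(x,y)\bigr\|_{L^p}\le C_{\eta,p}\,\psi(|x-y|).
\]
\end{proposition}

\paragraph{Proof idea.} An edge pays for its share of $V$ unless it is unusually fast. Fast edges are sparse in every tree of dyadic cubes. The cubes visited by a path are counted by the $H_r$, and these are bounded by $V$ because $\theta<1$. Hence $V$ appears on both sides of an inequality, with a small coefficient on the right. For the strip estimate, one edge covers most of the distance, and the two remaining gaps are treated recursively. See Appendix~\ref{ap:est}.

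\subsection{Growth sets and geodesics}
Let $\mathcal B_t\coloneqq\{x\in\Z^d:T(0,x)\le t\}$ and $\mathbf B_r\coloneqq\{x\in\R^d:D(0,x)\le r\}$.

\begin{corollary}[Random shape]\label{co:shape}
With $n(t)\coloneqq\psi^{-1}(t)$,
\[
 \left(\frac{\mathcal B_t}{n(t)},\ \frac{\#\mathcal B_t}{n(t)^d}\right)\xRightarrow[t\to\infty]{}\bigl(\mathbf B_1,\operatorname{Leb}(\mathbf B_1)\bigr),
\]
where compact sets carry the Hausdorff distance. The set $\mathbf B_1$ is not deterministic.
\end{corollary}

\begin{corollary}[Time is spent on long edges]\label{co:geo}
Geodesics exist almost surely. For $x,y\in\R^d$ and $\eps>0$,
\[
 \lim_{h\downarrow0}\limsup_{n\to\infty}\Pp\Biggl(\text{some geodesic $\gamma$ from $\fl{nx}$ to $\fl{ny}$ has}\sum_{e\in\gamma,\ |e|\le hn}\tau_e>\eps\psi(n)\Biggr)=0 .
\]
\end{corollary}
Both corollaries are proved in Appendix~\ref{ap:cor}.

\section{A logarithmic correction at the endpoint}\label{se:end}
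When $\theta=1$, the sum over scales that controls short edges diverges logarithmically, and the effect of this divergence depends on the dimension. Set
\[
 q\coloneqq\frac{d+1}2,\qquad\phi(r)\coloneqq\frac r{(\log r)^q}.
\]

\begin{theorem}[Endpoint order]\label{th:end}
Under Assumption~\ref{as} with $\psi(r)=r$, there are $c,C\in(0,\infty)$ such that
\begin{equation}\label{eq:endlow}
 \Pp\left(\inf_{|x|\ge r}T(0,x)\ge c\,\phi(r)\right)\xrightarrow[r\to\infty]{}1
\end{equation}
and, for all sufficiently large $|x|$,
\begin{equation}\label{eq:endup}
 \Ee[T(0,x)]\le C\phi(|x|).
\end{equation}
\end{theorem}
Thus $\Ee[T(0,x)]$ has exact order $\phi(|x|)$. By \eqref{eq:endlow} and Markov's inequality, the ratio of $\max\{|x|:x\in\mathcal B_t\}$ to $t(\log t)^{(d+1)/2}$ stays away from zero and infinity in probability as $t\to\infty$.

\paragraph{Proof idea.} Edges of length about $r$ that are crossed at speed $s$ have spatial density of order $r^{-d}/s$. Along a stretch of length $hr$, a path can move sideways by $r\sqrt h$ while gaining only $O(r)$ in length. It can therefore search a tube of volume $h^qr^d$, and it finds such an edge when $h^q$ is of order $s$. Each scale then covers a fraction $1/h$ of the distance. With $\log|x|$ scales available, $h$ is of order $\log|x|$. For the lower bound, we insert the fast edges of a path into a polygon, one scale at a time. The increases in polygon length telescope, so all scales share one budget for detours. Appendix~\ref{ap:end} proves both bounds.

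\section{Conclusions}
Throughout the superlinear phase, the passage time is carried by macroscopic edges, and these converge to a Poisson measure. Microscopic edges only connect them, at a cost that a thin independent strip can bear. The limit is therefore random and forgets the lattice, the slowly varying factor and the weight law. At the endpoint, logarithmically many scales contribute, and transverse detours raise the power of the logarithm to $(d+1)/2$. We leave open the convergence of $T(0,x)/\phi(|x|)$ at the endpoint, and the convergence of the geodesics themselves for $\theta<1$.

\appendix
\numberwithin{equation}{section}
\section{Variation and strip estimates}\label{ap:est}
For $0<\theta<1$, fix $0<\theta_-<\theta<\theta_+<1$. Potter's bounds \cite[Theorem~1.5.6]{BGT} give
\begin{equation}\label{eq:potter}
 c\left(\frac Rr\right)^{\theta_-}\le\frac{\psi(R)}{\psi(r)}\le C\left(\frac Rr\right)^{\theta_+},\qquad1\le r\le R.
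\end{equation}

\subsection{Counting long edges and summing short ones}
In this subsection $0<\theta<1$.
\begin{lemma}[Sum over scales]\label{le:scales}
Let $\gamma$ be a path. For $r\ge1$, its vertices meet at most $3^dH_r(\gamma)$ cubes of any grid of mesh $r$. For $n\ge1$,
\begin{equation}\label{eq:scales}
 \sum_{j\ge0,\ 2^j\le n}\psi(n2^{-j})\,H_{n2^{-j}}(\gamma)\le C\bigl(\psi(n)+V(\gamma)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Mark the first vertex. Mark a new vertex whenever the sum of $\min\{1,|e|/r\}$ since the last mark reaches one. There are at most $H_r(\gamma)$ marks. Every unmarked vertex is at distance less than $r$ from the preceding mark, so it lies in one of the $3^d$ cubes around that mark. This proves the first claim.

For $\ell,r\ge1$, \eqref{eq:potter} gives
\[
 \psi(r)\min\left\{1,\frac\ell r\right\}\le C\psi(\ell)
 \begin{cases}(r/\ell)^{\theta_-},&r\le\ell,\\(\ell/r)^{1-\theta_+},&r>\ell.\end{cases}
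\]
Summing over $r=n2^{-j}$, an edge of length $\ell$ contributes at most $C\psi(\ell)$ to \eqref{eq:scales}. The constant term of $H_r$ contributes at most $C\psi(n)\sum_j2^{-j\theta_-}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:var}]
\emph{Fast edges are sparse.} Let $\kappa,\delta>0$. An edge $e$ inside $\Lambda$ has level $k\in\{0,\ldots,m\}$ if $2^{k-1}<|e|_\infty\le2^k$. Call it fast if $\tau_e\le\delta\psi(2^k)$. Attach it to the dyadic subcube of $\Lambda$ of side $2^k$ that contains its lexicographically smaller endpoint. Let $Z_S$ be the number of fast edges attached to the cube $S$. Each edge is attached to exactly one cube, so the $Z_S$ are independent sums of independent Bernoulli variables. A cube of side $2^k$ has at most $C2^{2dk}$ attached edges. By \eqref{eq:edge}, each is fast with probability at most $C\delta2^{-2dk}$. Hence
\[
 \Ee[\ee^{\lambda Z_S}]\le\exp(C\delta\ee^\lambda),\qquad\lambda>0 .
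\]
A \emph{tree} is a family of dyadic subcubes that contains $\Lambda$ and the parent of each of its other members. Listing the children of each member in breadth-first order shows that there are at most $2^{2^dN}$ trees with $N$ members. Therefore
\[
 \Pp\Bigl(\sum_{S\in\mathcal T}Z_S>\kappa\,\#\mathcal T\text{ for some tree }\mathcal T\Bigr)
 \le\sum_{N\ge1}\exp\bigl\{N(2^d-\lambda\kappa+C\delta\ee^\lambda)\bigr\}.
\]
Given $\kappa$, choose $\lambda$ large and then $\delta$ small so that this is at most $\eps$. We work on the complementary event.

\emph{Closing the estimate.} Let $\gamma$ be self-avoiding in $\Lambda$. Let $N_k$ count the dyadic cubes of side $2^k$ that it visits, and let $X_k$ count its fast edges of level $k$. For each $j$, the visited cubes of side at least $2^j$ form a tree. The edges of $\gamma$ are distinct and attached to visited cubes, so
\[
 \sum_{k=j}^mX_k\le\kappa\sum_{k=j}^mN_k,\qquad0\le j\le m .
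\]
Multiply by $\psi(1)$ for $j=0$ and by $\psi(2^j)-\psi(2^{j-1})\ge0$ for $j\ge1$, and sum over $j$. Lemma~\ref{le:scales} yields
\[
 \sum_{k=0}^m\psi(2^k)X_k\le\kappa\sum_{k=0}^m\psi(2^k)N_k\le C\kappa\bigl(\psi(2^m)+V(\gamma)\bigr).
\]
An edge of level $k$ has $\psi(|e|)\le C\psi(2^k)$. If it is not fast, then $\psi(2^k)\le\tau_e/\delta$. Thus
\[
 V(\gamma)\le C_0\delta^{-1}\tau(\gamma)+C_0\kappa\bigl(\psi(2^m)+V(\gamma)\bigr),
\]
with $C_0$ independent of $\kappa$ and $\delta$. Take $\kappa\coloneqq\eps/(2C_0)$ and move the last term to the left.
\end{proof}

\begin{lemma}[Crossing an annulus]\label{le:cross}
For every $\eps\in(0,1)$ there is $c_\eps>0$ such that the following holds for all $z\in\R^d$ and $r\ge1$. With probability at least $1-\eps$, every path from $B(z,r)$ to the complement of $B(z,2r)$ has $\tau(\gamma)>c_\eps\psi(r)$. Consequently, almost surely all balls of $T$ are finite and geodesics exist.
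\end{lemma}
\begin{proof}
By \eqref{eq:edge}, the expected number of edges that have an endpoint in $B(z,2r)$, length above $r$ and weight at most $c_\eps\psi(r)$ is bounded by
\[
 Cr^d\sum_{x\in\Z^d,\ |x|>r}c_\eps|x|^{-2d}\le Cc_\eps .
\]
For small $c_\eps$, there is no such edge with probability at least $1-\eps/2$. On this event, consider a crossing with $\tau(\gamma)\le c_\eps\psi(r)$. Erase its loops and stop it when it first leaves $B(z,2r)$. Its edges have length at most $r$, so it lies in $B(z,3r)$, and hence in a fixed lattice cube of side $2^m\le16r$. Its total length is at least $r$. Since $\psi(\ell)\ge c\psi(r)\ell/r$ for $1\le\ell\le r$, we get $V(\gamma)\ge c_1\psi(r)$, with $c_1>0$ depending only on the model.

Apply Proposition~\ref{pr:var} with $\eps'\le\eps/2$ so small that $\eps'\psi(16r)\le c_1\psi(r)/2$ for all $r\ge1$. On its event, $\tau(\gamma)\ge c_1\psi(r)/(2C_{\eps'})$. This is a contradiction if $c_\eps<c_1/(2C_{\eps'})$.

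For fixed $x$, the quantity $\inf_{|y-x|>2r}T(x,y)$ increases with $r$ and tends to infinity in probability, hence almost surely. Balls are thus finite, and each passage time is a minimum over finitely many self-avoiding paths.
\end{proof}

\subsection{Connecting through a strip}
\begin{lemma}[Auxiliary weights]\label{le:aux}
Suppose $0<\theta<1$ or $\psi(r)=r$, and fix $\eta\in(0,1]$. For each $n$ there are weights $\widehat\tau_e$, whose law does not depend on $n$ and whose passage time satisfies $\widehat T\ge T^{n,[0,\eta]}$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The weights with $|e|>1$ are independent of each other and of the family of weights with $|e|=1$. They satisfy the lower bound in \eqref{eq:edge}, with a constant depending on $\eta$.
\item For every $p<\infty$, $\sup_{|e|=1}\Ee[\widehat\tau_e^{\,p}]<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
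We have $\Pp(Q(E_e^{n,I})\le t)=1-(1-F(t))^{|I|}\ge|I|F(t)$. Hence $\tau^{n,I}$ satisfies the lower bound in \eqref{eq:edge} with constant $c|I|$. Put $I\coloneqq[0,\eta/2]$ and $I'\coloneqq(\eta/2,\eta]$. Define
\[
 \widehat\tau_e\coloneqq\tau_e^{n,I}\quad(|e|>1),\qquad
 \widehat\tau_{\{x,y\}}\coloneqq\inf_{z\ne x,y}\bigl(\tau^{n,I'}_{\{x,z\}}+\tau^{n,I'}_{\{z,y\}}\bigr)\quad(|x-y|=1).
\]
Each $\widehat\tau_{\{x,y\}}$ is at least $T^{n,[0,\eta]}(x,y)$, which gives the comparison. Disjointness of $I$ and $I'$ gives (i).

The two-step paths in the infimum are edge-disjoint. Since $\psi(r)\le Cr$ for $r\ge1$, for large $t$ each of those with $|z-x|\le t^{1/(2d+2)}$ has weight at most $t$ with probability at least $c\eta^2$. Thus $\Pp(\widehat\tau_{\{x,y\}}>t)\le\exp(-c\eta^2t^{d/(2d+2)})$ for large $t$, proving (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:strip}]
Let $U(x,y)$ be the $\widehat\tau$-passage time that uses only edges of length at most $2|x-y|$, with $U(x,x)=0$. Set $f(r)\coloneqq\sup_{|x-y|\le r}\|U(x,y)\|_{L^p}$. Nearest-neighbor paths give $f(r)\le Cr$. By \eqref{eq:potter}, choose $\delta\in(0,\frac1{10})$ such that $\psi(\delta r)\le\psi(r)/4$ whenever $r\ge1/\delta$.

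Let $\rho\coloneqq|x-y|\ge1/\delta$. There are at least $c(\delta\rho)^{2d}$ edges between $B(x,\delta\rho)$ and $B(y,\delta\rho)$, all with length in $[0.8\rho,1.2\rho]$. Let $\xi$ be their least weight, attained at $\{x',y'\}$, with ties broken in a fixed order. By Lemma~\ref{le:aux}(i),
\[
 \Pp(\xi>t\psi(\rho))\le\ee^{-ct},\qquad0\le t\le\rho^{2d}.
\]
On $\{\xi\le\rho^{2d}\psi(\rho)\}$, use $U(x,y)\le U(x,x')+\xi+U(y',y)$. Given $x'$ and $y'$, the outer terms involve only edges of length at most $2\delta\rho<0.8\rho$. The weights of these edges are independent of $(\xi,x',y')$, so each outer term has $L^p$ norm at most $f(\delta\rho)$. On the complementary event, use a fixed nearest-neighbor path. By independence, its contribution to the $L^p$ norm is at most $C\rho\exp(-c\rho^{2d}/p)\le C$. Pairs at distance below $1/\delta$ contribute a constant. Therefore
\[
 f(r)\le C\psi(r)+2f(\delta r),\qquad\text{so}\qquad
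 \frac{f(r)}{\psi(r)}\le C+\frac12\,\frac{f(\delta r)}{\psi(\delta r)},\qquad r\ge1/\delta .
\]
Iteration shows that $f/\psi$ is bounded on $[1,\infty)$. Finally, $T^{n,[0,\eta]}\le\widehat T\le U$.
\end{proof}

\section{Proof of the scaling limit}\label{ap:limit}
Throughout this appendix, $0<\theta<1$ and the model at scale $n$ has the weights $\tau^n$ of \eqref{eq:coupling}. Proposition~\ref{pr:strip} with $\eta=1$ gives
\begin{equation}\label{eq:mom}
 \|D_n(x,y)\|_{L^p}\le C_p\,\frac{\psi(n|x-y|+\sqrt d)}{\psi(n)}\xrightarrow[n\to\infty]{}C_p|x-y|^\theta .
\end{equation}

\subsection{Atoms and lattice edges}
Consider an atom $(u,v,w,a)$ of cost $t$ with $\fl{nu}\ne\fl{nv}$. Its lattice cost is
\[
 t^{(n)}\coloneqq\frac{Q(n^{-2d}w)}{\psi(n)J(\fl{nu}-\fl{nv})}.
\]
Thus $\tau^n_e/\psi(n)$ is the least lattice cost among the atoms that correspond to $e$.

\begin{lemma}[Matching costs]\label{le:match}
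For each atom with $u\ne v$, we have $t^{(n)}\to t$. Given $0<h<R<\infty$ and $A<\infty$, there are deterministic $\zeta_n\to0$ such that the following holds for large $n$. If $hn\le|e|\le Rn$ and $\tau^n_e\le A\psi(n)$, then the atom attaining the minimum in \eqref{eq:coupling} has cost at most $(1+\zeta_n)\tau_e^n/\psi(n)$.
\end{lemma}
\begin{proof}
Write
\[
 \frac{t^{(n)}}t=\frac{Q(n^{-2d}w)}{n^{-2d}w}\cdot
 \frac1{n^{2d}\psi(n)J(\fl{nu}-\fl{nv})\|u-v\|^{2d+\theta}} .
\]
The convergence $\psi(nr)/\psi(n)\to r^\theta$ is locally uniform in $r>0$, because $\psi$ is monotone. Hence the second factor tends to one uniformly for $|u-v|$ in compact subsets of $(0,\infty)$. The first factor tends to one for fixed $w$. For the edges in the second claim, $Q(E_e^n)\le Cn^{-2d}$. Since $Q$ is positive and nondecreasing, this forces $E_e^n=n^{-2d}w$ to tend to zero uniformly. The first factor then tends to one uniformly as well.
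\end{proof}

\subsection{Convergence at two points}
Fix $x,y\in\R^d$. For a path $\gamma$, put $\tau^{>r}(\gamma)\coloneqq\sum_{e\in\gamma,\,|e|>r}\tau_e^n$.

\begin{lemma}[Extracting a chain]\label{le:chain}
Given $K>0$ and $\eps\in(0,1)$, there is $h_0>0$ such that the following holds for all large $n$. With probability at least $1-3\eps$, every geodesic $\gamma$ from $\fl{nx}$ to $\fl{ny}$ satisfies
\[
 D^K(x,y)\le\frac{\tau^{>h_0n}(\gamma)}{\psi(n)}+\eps .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:mom}, choose $A$ with $\Pp(D_n(x,y)>A)\le\eps$ for large $n$. By \eqref{eq:potter}, choose $R\ge|x|+\sqrt d$ with $c_\eps\psi(Rn)\ge A\psi(n)$ for all $n$. Lemma~\ref{le:cross} shows that, with probability at least $1-2\eps$, every geodesic has weight at most $A\psi(n)$ and stays in $B(0,2Rn)$. Geodesics are self-avoiding. Apply Proposition~\ref{pr:var} in a cube of side at most $CRn$ that contains this ball. With probability at least $1-3\eps$, every geodesic also has $V(\gamma)\le A'\psi(n)$, where $A'$ does not depend on $n$. We work on this event.

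Fix an integer $M\ge1$ and put $h_0\coloneqq2^{-M}$. For large $n$, we have $nh_0\ge2\sqrt d$ and $\psi(n2^{-j})\ge\frac122^{-j\theta}\psi(n)$ for $1\le j\le M$. Then \eqref{eq:scales} gives
\[
 \sum_{j=1}^M2^{-j\theta}H_{n2^{-j}}(\gamma)\le A'',
\]
with $A''$ independent of $n$ and $M$. Hence some $h\in\{2^{-1},\ldots,2^{-M}\}$ satisfies $h^\theta H_{nh}(\gamma)\le A''/M$.

Suppose $\gamma$ has $m$ edges longer than $nh$. They split the other edges into $m+1$ consecutive, possibly empty, groups with total lengths $S_0,\ldots,S_m$. Then $H_{nh}(\gamma)=m+1+\sum_iS_i/(nh)$. Replace each long edge by its minimizing atom, traversed in the same direction. This gives a chain from $x$ to $y$ with
\[
 |g_i|\le\frac{S_i+2\sqrt d}n\le\frac{S_i}n+h .
\]
Since $z^\theta\le h^\theta(1+z/h)$ for $z\ge0$,
\[
 \sum_{i=0}^m|g_i|^\theta\le h^\theta\sum_{i=0}^m\left(2+\frac{S_i}{nh}\right)\le2h^\theta H_{nh}(\gamma)\le\frac{2A''}M .
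\]
The long edges have lengths in $[h_0n,4Rn]$ and weights at most $A\psi(n)$. Lemma~\ref{le:match} therefore yields
\[
 D^K(x,y)\le\frac{\tau^{>h_0n}(\gamma)}{\psi(n)}+A|\zeta_n|+\frac{2KA''}M .
\]
Take $M\ge4KA''/\eps$, and then $n$ large.
\end{proof}

\begin{lemma}[Two-point limit]\label{le:two}
The variable $D(x,y)$ is integrable, and $D_n(x,y)\to D(x,y)$ in $L^1$.
\end{lemma}
\begin{proof}
We omit the arguments $(x,y)$.

\emph{Lower bound.} Lemma~\ref{le:chain} shows that $(D^K-D_n)^+\to0$ in probability. The convergence holds in $L^1$ because $D^K\le K|x-y|^\theta$. By \eqref{eq:mom}, $\Ee[D^K]\le\liminf_n\Ee[D_n]\le C$, uniformly in $K$. Monotone convergence gives $\Ee[D]<\infty$ and $D^K\to D$ in $L^1$. Hence
\begin{equation}\label{eq:half}
 \Ee[(D-D_n)^+]\xrightarrow[n\to\infty]{}0 .
\end{equation}

\emph{Upper bound.} Fix $\eta\in(0,1)$, and let $\Pi'$ consist of the atoms with label above $\eta$. Define $D'^{K}$ and $D'$ by \eqref{eq:D}, using only $\Pi'$. If labels are ignored, multiplying all ranks by $1-\eta$ turns $\Pi'$ into a copy of $\Pi$. Thus $(1-\eta)D'$ has the law of $D$.

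Let $\Ee'$ denote integration over the atoms with label in $[0,\eta]$, with $\Pi'$ fixed. These atoms are independent of $\Pi'$. Take any chain in $\Pi'$ from $x$ to $y$. For large $n$, the two endpoints of each of its atoms lie in different cells. We follow the corresponding lattice edges and cross each gap in time $T^{n,[0,\eta]}$. With $K\coloneqq C_{\eta,1}$, Proposition~\ref{pr:strip} and Lemma~\ref{le:match} give
\[
 \Ee'[D_n]\le\sum_{i=1}^mt_i^{(n)}+K\sum_{i=0}^m\frac{\psi(n|g_i|+\sqrt d)}{\psi(n)}
 \xrightarrow[n\to\infty]{}\sum_{i=1}^mt_i+K\sum_{i=0}^m|g_i|^\theta .
\]
Taking the infimum over chains, $\limsup_n\Ee'[D_n]\le D'^K\le D'$ almost surely. The empty chain bounds $\Ee'[D_n]$ by a deterministic constant. Reverse Fatou therefore gives
\[
 \limsup_{n\to\infty}\Ee[D_n]\le\Ee[D']=\frac{\Ee[D]}{1-\eta}.
\]
Let $\eta\downarrow0$. Together with \eqref{eq:half}, the identity $|D_n-D|=D_n-D+2(D-D_n)^+$ completes the proof.
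\end{proof}

\subsection{Uniform convergence and properties of the limit}
\begin{proof}[Proof of Theorem~\ref{th:limit}]
\emph{Equicontinuity.} We may take $R$ to be an integer and $p>d/\theta_-$. Put $\beta\coloneqq\theta_--d/p$ and $x_j\coloneqq2^{-j}\fl{2^jx}$. For a pseudometric $\Delta$, let $Y_j(\Delta)$ be the maximum of $\Delta(x',y')$ over $x',y'\in2^{-j}\Z^d\cap[-R,R]^d$ with $|x'-y'|_\infty\le2^{-j}$. There are at most $C2^{jd}$ such pairs. Define $j_*$ by $2^{j_*}\le n<2^{j_*+1}$. Then \eqref{eq:mom} and \eqref{eq:potter} give $\|Y_j(D_n)\|_{L^p}\le C2^{-j\beta}$ for $0\le j\le j_*$.

The variable $Y_*\coloneqq\sup_{x\in[-R,R]^d}D_n(x,x_{j_*})$ is a maximum over at most $Cn^d$ pairs of lattice points at bounded distance. Hence $\|Y_*\|_{L^p}\le Cn^{d/p}/\psi(n)\le Cn^{-\beta}$. If $|x-y|\le2^{-i}$ and $0\le i\le j_*$, the triangle inequality gives
\[
 D_n(x,y)\le2\sum_{j=i}^{j_*}Y_j(D_n)+2Y_* .
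\]
Thus, for $0<h\le1$,
\begin{equation}\label{eq:mod}
 \Bigl\|\sup_{x,y\in[-R,R]^d,\ |x-y|\le h}D_n(x,y)\Bigr\|_{L^p}\le C(h+n^{-1})^\beta .
\end{equation}

Lemma~\ref{le:two}, \eqref{eq:mom} and Fatou's lemma give $\|D(x,y)\|_{L^p}\le C_p|x-y|^\theta$. So $\|Y_j(D)\|_{L^p}\le C2^{-j(\theta-d/p)}$. Since $D^K$ is continuous and at most $D$, we have $D^K(x,y)\le2\sum_{j\ge i}Y_j(D)$ for all $x,y\in[-R,R]^d$ with $|x-y|\le2^{-i}$. Letting $K\to\infty$ gives the same bound for $D$. Hence $D$ is finite, satisfies \eqref{eq:mod} with right side $Ch^{\theta-d/p}$, and is locally H\"older of every order below $\theta$.

Every pseudometric satisfies $|\Delta(x,y)-\Delta(x',y')|\le\Delta(x,x')+\Delta(y,y')$. Lemma~\ref{le:two} on a finite grid and the two modulus bounds therefore give uniform convergence on $[-R,R]^{2d}$ in probability. The modulus bounds with $h=1$ show that the suprema are bounded in every $L^p$. This proves \eqref{eq:limit}.

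\emph{Positivity and compact balls.} For $z\in\R^d$ and $r>0$, let
\[
 X(z,r)\coloneqq\inf\{D(x,y):|x-z|<r,\ |y-z|>2r\}.
\]
Choose a sequence of scales along which $D_n\to D$ locally uniformly almost surely. If $X(z,r)<c_\eps r^\theta$, then the event of Lemma~\ref{le:cross} with center $nz$ and radius $nr$ fails for all large $n$ in this sequence. Fatou's lemma gives $\Pp(X(z,r)<c_\eps r^\theta)\le\eps$. Hence almost surely $X(z,r)>0$ for all rational $z$ and $r$, so $D$ is a metric.

Also, $\inf_{|y|>2r}D(0,y)\ge X(0,r)$ increases to infinity almost surely. Closed $D$-balls are thus bounded, and they are closed by continuity. If $D(x_k,x)\to0$, then $(x_k)$ is bounded and its only Euclidean limit point is $x$. This proves (i).

\emph{Invariance.} The map $(u,v,w,a)\mapsto(z+\lambda Ou,z+\lambda Ov,\lambda^{-2d}w,a)$ preserves the intensity of $\Pi$, since $|\det O|=1$. It multiplies both the costs and the quantities $\|g_i\|^\theta$ by $\lambda^\theta$. This proves (ii).

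\emph{Randomness.} By continuity, for small $h>0$ the event
\[
 \sup_{|u-x|<h}D(x,u)+\sup_{|v-y|<h}D(v,y)<\frac\eps2
\]
has positive probability. So does the event that some atom with $|u-x|<h$ and $|v-y|<h$ has cost below $\eps/2$. Both events are preserved by adding atoms, and such events are positively correlated under a Poisson law \cite[Theorem~20.4]{LP}. On their intersection, $D(x,y)<\eps$. Since $D(x,y)>0$ almost surely, (iii) follows.
\end{proof}

\subsection{Shape and geodesics}\label{ap:cor}
\begin{proof}[Proof of Corollary~\ref{co:shape}]
Put $n\coloneqq n(t)$ and realize $T$ as $T^n$. The set $\mathcal A_n\coloneqq\{x:D_n(0,x)\le1\}$ is the union of the cells $(z+[0,1)^d)/n$ over $z\in\mathcal B_t$. Its volume is $\#\mathcal B_t/n^d$, and its Hausdorff distance from $\mathcal B_t/n$ is at most $\sqrt d/n$. By Lemma~\ref{le:cross} and Theorem~\ref{th:limit}(i), for large $R$ both $\mathcal A_n$ and $\mathbf B_2$ lie in $[-R,R]^d$ with probability close to one, uniformly in $n$. Hence \eqref{eq:limit} gives
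\[
 \Pp(\mathbf B_{1-\eps}\subset\mathcal A_n\subset\mathbf B_{1+\eps})\xrightarrow[n\to\infty]{}1,\qquad0<\eps<1 .
\]
It remains to show that $r\mapsto(\mathbf B_r,\operatorname{Leb}(\mathbf B_r))$ is almost surely continuous at $r=1$. The volume and the functions $r\mapsto\operatorname{dist}(z,\mathbf B_r)$, for rational $z$, are monotone. Outside a countable set of radii they are all continuous. At such a radius the balls are Hausdorff continuous, because distance functions are $1$-Lipschitz in $z$ and the balls are compact. By Fubini's theorem, almost every fixed radius is almost surely a continuity point. By Theorem~\ref{th:limit}(ii), every fixed radius is.

Finally, $\mathbf B_1$ is compact but contains each given point with positive probability, so it is not deterministic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:geo}]
Existence is part of Lemma~\ref{le:cross}. Apply Lemma~\ref{le:chain} with parameters $K$ and $\eps'$. On its event, for $h\le h_0$, every geodesic satisfies
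\[
 \frac1{\psi(n)}\sum_{e\in\gamma,\ |e|\le hn}\tau^n_e\le D_n(x,y)-D^K(x,y)+\eps' .
\]
The right side converges in $L^1$ to $D(x,y)-D^K(x,y)+\eps'$. Let $K\to\infty$ and $\eps'\downarrow0$.
\end{proof}

\section{Endpoint bounds}\label{ap:end}
Here $\psi(r)=r$ and $q=(d+1)/2$.

\subsection{Nested polygons and the lower bound}
\begin{lemma}[Volume of a detour]\label{le:tube}
For $r,m\ge1$ and a unit vector $\sigma\in\R^d$, set
\[
 G(w)\coloneqq\frac{|w|}{mr}+\frac{|w|-w\cdot\sigma}r\ge0 .
\]
Then $\sum_{w\in\Z^d}\ee^{-G(w)}\le Cr^dm^q$, with $C$ depending only on $d$.
\end{lemma}
\begin{proof}
The function $G$ is $3$-Lipschitz, so the sum is at most $C\int_{\R^d}\ee^{-G}$. In polar coordinates, this integral equals
\[
 (d-1)!\,r^d\int_{\mathbf S^{d-1}}\left(\frac1m+1-s\cdot\sigma\right)^{-d}\dd s .
\]
For $d=1$, the last integral is at most $m+\frac12$. For $d\ge2$, it is at most
\[
 C\int_0^\pi(m^{-1}+\varphi^2)^{-d}\varphi^{d-2}\dd\varphi\le Cm^{d-\frac{d-1}2}=Cm^q.\qedhere
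\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:endlow}]
Let $n=2^m$ for an integer $m\ge1$. Put $r_j\coloneqq n2^{-j}$ for $0\le j\le m$, and $\delta\coloneqq c_0m^{-q}$, with $c_0>0$ chosen below. In this proof, an edge has level $j$ if $r_j/2<|e|\le r_j$. It is fast if $\tau_e\le\delta|e|$, and $p(e)$ denotes the probability of this event. By \eqref{eq:edge}, for every site $z$,
\begin{equation}\label{eq:dens}
 \sum_{e\ni z\text{ of level }j}p(e)\le C\delta r_j^{-d}.
\end{equation}

\emph{A weighted first moment.} Consider a finite, possibly empty, sequence of oriented edges of levels at most $k\le m$. Let $X_j$ be its number of edges of level $j$. Let $P_j$ be the closed polygon that starts at $0$, visits in order the initial points of the edges of level at most $j$, and returns to $0$. Write $L_j$ for its length, with $L_{-1}\coloneqq0$. By the triangle inequality, $L_j$ is nondecreasing in $j$. The polygon $P_{j-1}$ has $M_j\coloneqq1+X_0+\cdots+X_{j-1}$ segments, some possibly degenerate. Give the sequence the weight
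\[
 W_k\coloneqq\exp\sum_{j=0}^k\left(74X_j-M_j-\frac{L_j}{mr_j}-\frac{L_j-L_{j-1}}{r_j}\right).
\]
Let $Z_k$ be the sum of $W_k$ over the sequences whose underlying edges are distinct and fast. By independence, $\Ee[Z_k]\le\overline Z_k$, where $\overline Z_k$ is the sum of $W_k\prod p(e)$ over all sequences of levels at most $k$. Put $\overline Z_{-1}\coloneqq1$. We claim that $\overline Z_k\le\overline Z_{k-1}$.

Fix the subsequence of levels below $k$. The edges of level $k$ are inserted into $M_k$ slots, one for each segment of $P_{k-1}$, and the sum over insertions factorizes over the slots. Consider a segment from $z$ to $z'$. Choose a unit vector $\sigma$ with $(z'-z)\cdot\sigma=|z'-z|$. Inserting $i\ge0$ edges replaces this segment by steps $w_1,\ldots,w_{i+1}\in\Z^d$ with sum $z'-z$. The slot contributes $\sum_l|w_l|$ to $L_k$ and $\sum_l(|w_l|-w_l\cdot\sigma)$ to $L_k-L_{k-1}$. Its length penalty is therefore $\sum_lG(w_l)$, with $G$ as in Lemma~\ref{le:tube} for $r=r_k$.

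Discard the nonnegative term $G(w_{i+1})$. The steps $w_1,\ldots,w_i$ determine the inserted initial points, and \eqref{eq:dens} bounds the sum over the terminal points. The sum over all insertions in the slot is thus at most
\[
 \sum_{i\ge0}\bigl(\ee^{74}\cdot C\delta r_k^{-d}\cdot Cr_k^dm^q\bigr)^i=\sum_{i\ge0}(C'c_0)^i\le2
\]
for small $c_0$. Since $2^{M_k}\ee^{-M_k}\le1$, the claim follows. Hence $\Ee[Z_k]\le1$.

\emph{A good event.} Fix an integer $k_0\ge1$ and take $m\ge k_0$. Exclude the following three events:
\begin{enumerate}[label=(\alph*)]
\item some edge with an endpoint in $B(0,n)$ has $|e|>n$ and $\tau_e\le\delta n$;
\item some fast edge of level below $k_0$ has an endpoint in $B(0,n)$;
\item $Z_k>\ee^k$ for some $k\in\{k_0,\ldots,m\}$.
\end{enumerate}
By \eqref{eq:edge}, \eqref{eq:dens} and Markov's inequality, their total probability is at most
\begin{equation}\label{eq:bad}
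 C\delta+C\delta2^{dk_0}+2\ee^{-k_0}.
\end{equation}

\emph{Closing the estimate.} Suppose that none of (a)--(c) occurs, and that a self-avoiding path from $0$ has total length at least $n$ and weight at most $\delta n/2$. Stop it when its length first reaches or exceeds $n$. All its vertices except the last lie in $B(0,n)$. Since (a) fails, its edges have length at most $n$. Form the sequence of its fast edges. Their initial points lie on an initial part of the path of length below $n$, so $L_j\le2n$ for all $j$.

For $k\ge k_0$, the subsequence of levels at most $k$ has $W_k\le Z_k\le\ee^k$. For $k<k_0$, we have $X_k=0$. In both cases,
\[
 74X_k\le k+\sum_{j=0}^k\left(M_j+\frac{L_j}{mr_j}+\frac{L_j-L_{j-1}}{r_j}\right).
\]
Multiply by $r_k$ and sum over $0\le k\le m$. With $S\coloneqq\sum_kr_kX_k$, we use
\[
 \sum_kkr_k\le2n,\qquad\sum_{k\ge j}r_k\le2r_j,\qquad\sum_jr_jM_j\le2n+S,
\]
and
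\[
 \sum_j\frac{L_j}m\le4n,\qquad\sum_j(L_j-L_{j-1})\le2n .
\]
This gives $74S\le2n+2(2n+S+4n+2n)$, that is, $S\le n/4$. The fast edges have total length at most $S$. The other edges therefore have total length at least $3n/4$ and total weight at least $3\delta n/4$, a contradiction.

Hence $\inf_{|x|\ge n}T(0,x)\ge\delta n/2$ outside an event of probability at most \eqref{eq:bad}. Since $\delta\to0$, this probability tends to zero on letting $m\to\infty$ and then $k_0\to\infty$. For a general radius $r$, choose $n=2^m$ with $n\le r<2n$.
\end{proof}

\subsection{Shortcuts in tubes and the upper bound}
\begin{proof}[Proof of \eqref{eq:endup}]
Use the weights of Lemma~\ref{le:aux} with $\eta=1$, and now put $r_k\coloneqq100^k$. For $x,y\in\R^d$, let $U_k(x,y)$ be the $\widehat\tau$-passage time from $\fl x$ to $\fl y$ that uses only edges of length at most $2r_k$. For an integer $k_0\ge24q$ and a constant $A$, both chosen below, define
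\[
 \mu_k\coloneqq A\prod_{i=k_0+1}^k\left(1-\frac qi\right),\qquad k\ge k_0 .
\]
Then $c_1Ak^{-q}\le\mu_k\le C_1Ak^{-q}$, where $c_1,C_1>0$ depend only on $k_0$ and $d$. We prove by induction that
\begin{equation}\label{eq:ind}
 \Ee[U_k(x,y)]\le\mu_k(|x-y|+r_k),\qquad x,y\in\R^d,\quad k\ge k_0 .
\end{equation}
For $k=k_0$ and large $A$, this follows by using nearest-neighbor paths. Let $k>k_0$. Write $r\coloneqq r_k$, $\mu\coloneqq\mu_{k-1}$, $h\coloneqq k/(4q)\ge6$ and $\ell\coloneqq hr$.

\emph{One segment of length $\ell$.} Suppose $y=x+\ell\sigma$ with $|\sigma|=1$. A candidate is a pair $(z,z')$ of lattice points such that
\[
 z=x+s\sigma+\xi,\qquad\frac\ell3\le s\le\frac\ell2,\qquad\xi\perp\sigma,\qquad|\xi|\le\frac{\sqrt{\ell r}}{10},\qquad|z'-z-r\sigma|\le\frac r{10}.
\]
Distinct candidates give distinct edges, with lengths in $[0.9r,1.1r]$. For large $k_0$, there are at least $c\,\ell(\ell r)^{(d-1)/2}r^d=ch^qr^{2d}$ candidates. Call a candidate successful if its weight is at most $\mu r/10$. By Lemma~\ref{le:aux}(i), successes are independent and their expected number is at least
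\[
 ch^qr^{2d}\min\{1,\mu r^{-2d}\}=c\min\{h^qr^{2d},h^q\mu\}.
\]
Choose $k_0$ large, and then $A$ large, so that this is at least one for all $k>k_0$. This is possible because $h^q\mu\ge c_1A(4q)^{-q}$. A success then occurs with probability at least $1-\ee^{-1}>\frac12$.

Both $s$ and $\ell-s-r$ are at least $\ell/3$. The inequality $\sqrt{a^2+b^2}\le a+b^2/(2a)$ therefore gives, for every candidate,
\[
 |z-x|+|y-z'|\le\ell-r+\frac{3|\xi|^2}\ell+\frac r{10}\le\ell-0.87r .
\]
The candidate weights are independent of $U_{k-1}$, since $0.9r>2r_{k-1}$. Condition on them. If there is a success, use the first successful candidate in a fixed order, and apply \eqref{eq:ind} at level $k-1$ to the two remaining pieces. The conditional mean of $U_k(x,y)$ is then at most
\[
 \mu(\ell-0.87r+0.02r)+0.1\mu r=\mu(\ell-0.75r).
\]
Otherwise it is at most $\mu(\ell+0.01r)$. Averaging, $\Ee[U_k(x,y)]\le\mu(\ell-r/4)$.

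\emph{A general segment.} Divide $[x,y]$ into $N\coloneqq\fl{|x-y|/\ell}$ segments of length $\ell$ and a remainder. Apply \eqref{eq:ind} at level $k-1$ to the remainder. Since $Nr/4\ge|x-y|/(4h)-r/4$ and $1/(4h)=q/k\le1/24$,
\[
 \Ee[U_k(x,y)]\le\mu\left(|x-y|-\frac{Nr}4+\frac r{100}\right)
 \le\mu\left(1-\frac qk\right)|x-y|+0.26\mu r\le\mu_k(|x-y|+r).
\]
This proves \eqref{eq:ind}. For large $|x|$, choose $k$ with $r_k\le|x|<r_{k+1}$. Then $\Ee[T(0,x)]\le2\mu_k|x|\le C\phi(|x|)$.
\end{proof}

\section*{\normalfont\scshape AI Assistance Declaration}
This manuscript, including its proofs, was written by an AI system. The account of the percolation and physics literature was not checked against the original texts, and novelty is claimed to the best of our knowledge.

\end{document}
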